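\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}^2}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Strong solutions for quasistatic fracture]{Strong solutions for quasistatic brittle fracture in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Francfort--Marigo quasistatic evolutions of a three-dimensional brittle body, with scalar displacement and quadratic elastic energy, starting from a closed (possibly empty) crack. We prove that at every time the crack of any such evolution is closed, up to a set of zero area. This holds up to the Dirichlet boundary when the boundary is $C^1$ and the loading is Lipschitz in space. In particular, the weak solutions of Francfort and Larsen are strong solutions. This was previously known in dimension two.
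\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In the variational theory of brittle fracture of Francfort and Marigo \cite{FM}, a state of a body $\Omega\subset\R^d$ consists of a closed crack $K$ and of a displacement $u$ which is regular away from $K$. Its energy is
\begin{equation}\label{eq:energy}
\int_{\Omega\setminus K}f(x,\nabla u)\dd x+\mathcal H^{d-1}(K)\,.
\end{equation}
Minimizers of \eqref{eq:energy} are found in two stages. One first solves a weak problem in $SBV$, where the jump set $J_u$ replaces $K$. One then shows that the weak solution is \emph{strong}, that is, that $J_u$ is closed up to an $\mathcal H^{d-1}$-null set. For $f=|\xi|^p$ the second stage is the theorem of De Giorgi, Carriero and Leaci \cite{DCL}. It has been extended to Dirichlet problems \cite{CL}, to nonhomogeneous integrands \cite{FMT} and to linearized elasticity \cite{CCI}. Leone, Scilla, Solombrino and Verde proved it for energies with variable exponent in \cite{LSSV}, which is the starting point of this work, and for more general growths in \cite{LSSV2}.

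These results concern a single minimization. The model of \cite{FM}, however, is an evolution: the loading changes in time, cracks cannot heal, and at each instant only the \emph{new} part of the crack has to be paid for. Weak evolutions $t\mapsto(u(t),\Gamma(t))$ were constructed in every dimension by Francfort and Larsen \cite{FL} for $f=|\xi|^2$, and later for other energies in \cite{DFT,FS,CF}. In these constructions $\Gamma(t)$ is a countable union of jump sets. It has finite measure, but the construction does not prevent it from being dense, and so it gives no open set on which $u(t)$ solves the equilibrium equation.

In the plane, closed cracks were obtained in \cite{DT,Ch} under an a priori bound on the number of connected components, and by Babadjian and Giacomini \cite{BG} without such a bound. To our knowledge the problem has remained open in every dimension $d\ge3$.

The obstacle is that minimality at a fixed time says nothing about the old crack: a constant displacement is in equilibrium with any crack whatsoever. The static theory applies to each step of a time-discrete scheme, but its constants degenerate with the number of steps. In the plane one can get around this, because a short crack misses many circles, and inside such a circle the first crack to appear is a static minimizer. In $\R^3$ a set of small area may meet every sphere. It may also contain many thin tubes, each of which carries its own load across the ball, and does so as often as the loading changes.

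\medskip
\noindent\emph{Description of our results.} We solve the problem in dimension three, for scalar displacements and $f(x,\xi)=\A(x)\xi\cdot\xi$ with $\A$ continuous and positive definite. Theorem~\ref{thm:main} states that for \emph{every} weak evolution issuing from a closed crack, and for every time $t$, there is a relatively closed set $K(t)$ with
\[
\HH\big(K(t)\,\triangle\,\Gamma(t)\big)=0\,.
\]
Inside $\Omega$ this needs no more on the data than the existence theorem of \cite{FL}. For a $C^1$ Dirichlet boundary and a loading which is Lipschitz in space it holds up to that boundary, and $(u(t),K(t))$ is then a strong evolution. No topological condition is imposed on the crack.

The result follows from a density estimate (Theorem~\ref{thm:density}). Locally, and away from the initial crack, the points $x\in K(t)$ where $\HH(K(t)\cap \overline B_r(x))<\theta r^2$ can be covered by $Cr^{-2}\exp(-\theta^{-\beta})$ balls of radius $2r$. In particular
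\[
\HH\big(K(t)\cap \overline B_r(x)\big)\ge c\,r^2|\log r|^{-1/\beta}
\]
at every point of the new crack. We do not prove this pointwise bound without the logarithm. The cases $d\ge4$, nonquadratic growth and linearized elasticity also remain open (see Remark~\ref{rem:dim}).

The proof has two parts. The first is local (Theorem~\ref{thm:closing}). We take $N$ increasing cracks of small area in a ball, each in equilibrium with a load of its own, and we estimate the total cost of closing the $N$ increments near the centre. The static theory gives a bound linear in $N$, and we improve it to a power of $\log N$. To do so we cut the tubes thinner than $h$ along a few spheres. This costs an area of order $h$ and therefore, by minimality, changes the elastic solution by an energy of order $h$. After the cut only about $1/h$ independent loads reach the centre, and a determinant argument shows that each of them can be spent only a logarithmic number of times. The factors $h$ and $1/h$ compensate.

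The second part is global. By the energy balance, the evolution is a sequence of $N$ incremental minimizations up to an error $N^{-1/2}$, and disjoint balls have to share this error. Since the local estimate loses only logarithms, we may take $N$ so large that the error matters in very few balls. In the others a decay iteration as in \cite{DCL,LSSV} can be carried out.

Several tools have relatives elsewhere. Lemma~\ref{lem:partition} is a continuous version of the expander decomposition of a graph \cite{KVV}, close in spirit to the planar decomposition in \cite{Fr2}. The piecewise translations of Lemma~\ref{lem:bounded} are modelled on \cite{Fr}. The exponential decay of solutions with vanishing local averages comes from numerical homogenization \cite{BL,MP}, and the use of a determinant to sum increments of quadratic forms from sequential regression \cite{LW}.

\medskip
\noindent\emph{Outline of the paper.} Section~\ref{sec:prel} collects the facts on $SBV$ that we need (Subsection~\ref{sec:sbv}), a decomposition of a cracked cube (Subsection~\ref{sec:dec}) and the local notion of stability (Subsection~\ref{sec:stable}). Section~\ref{sec:closing} proves the local estimate. In Section~\ref{sec:strong} we describe the evolutions (Subsection~\ref{sec:assump}), establish a decay lemma (Subsection~\ref{sec:decay}), and deduce the density lower bound and the main theorem (Subsection~\ref{sec:density}).

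\section{Basic notation and preliminaries}\label{sec:prel}

We work in $\R^3$. The open ball of centre $x$ and radius $r$ is $B_r(x)$, and $B_r:=B_r(0)$. For a measurable set $E$ we write $|E|$ for its volume, $E^1$ for the set of its points of density one, $\partial^*E$ for its essential boundary and $P(E,U)$ for its perimeter in $U$. Inclusions between sets of finite $\HH$ measure are understood up to $\HH$-null sets. A number $L\ge1$ is fixed throughout. Unless stated otherwise, $C$ denotes constants depending only on $L$.

\subsection{$SBV$ and $GSBV$ functions. Poincar\'e-type inequality}\label{sec:sbv}

Our references are \cite[Chapter~4]{AFP} and \cite[Section~2]{DFT}. For a ball or cube $U$, the space $GSBV^2(U)$ consists of the measurable functions $v\colon U\to\R$ whose truncations are in $SBV(U)$ and which satisfy $\nabla v\in L^2$ and $\HH(J_v)<\infty$. It is a vector lattice, and it is stable under multiplication by Lipschitz functions and by characteristic functions of sets of finite perimeter. For Borel $\psi\ge0$ the coarea formula gives
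\begin{equation}\label{eq:coarea}
\int_\R\int_{U\cap\partial^*\{v>s\}\setminus J_v}\psi\dd\HH\dd s=\int_U\psi|\nabla v|\dd x\,.
\end{equation}

Let $\Gamma$ be a Borel set with $\HH(\Gamma)<\infty$. If $v_j\to v$ in $L^2$, $(\nabla v_j)$ is bounded in $L^2$ and $J_{v_j}\subset\Gamma$, then $v\in GSBV^2(U)$, $\nabla v_j\rightharpoonup\nabla v$ and $J_v\subset\Gamma$. The last assertion follows from Ambrosio's lower semicontinuity theorem, applied in the complement of compact subsets of $\Gamma$.

We will glue functions along spheres. If $v,w\in GSBV^2(B_1)$ and $0<a<b<1$, by Fubini's theorem there is $s\in(a,b)$ such that $v\chi_{B_s}+w\chi_{B_1\setminus B_s}$ jumps on $\partial B_s$ in a set of measure at most
\begin{equation}\label{eq:glue}
|\{v\ne w\}\cap(B_b\setminus B_a)|/(b-a)\,.
\end{equation}

The next statement is due to \cite{DCL}; see \cite[Theorem~4.14 and Proposition~7.5]{AFP}.

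\begin{theorem}\label{thm:poincare}
Let $v\in SBV(B_1)$, with $\nabla v\in L^2$ and with $\HH(J_v)$ below an absolute constant. Then $v$ has a two-sided truncation $\bar v$ such that
\[
\|\bar v-\med v\|_{L^6}\le C\|\nabla v\|_{L^2}\,,\qquad|\{\bar v\ne v\}|\le C\,\HH(J_v)^{3/2},
\]
where $\med v$ is a median of $v$. If $(\nabla v_j)$ is bounded in $L^2$ and $\HH(J_{v_j})\to0$, then along a subsequence $\bar v_j-\med v_j\to v$ in $L^2$ and $\nabla\bar v_j\rightharpoonup\nabla v$, for some $v\in H^1(B_1)$.
\end{theorem}

\subsection{Decomposition of a cracked cube}\label{sec:dec}

We need a Poincar\'e inequality which holds for all functions jumping on a given set, with no smallness assumption and no exceptional set. A measurable subset $W$ of a cube $Q$ is called \emph{minor} if $|W|\le|Q|/2$.

\begin{lemma}\label{lem:partition}
Let $Q$ be an open cube and let $\Gamma\subset Q$ be a Borel set with $\HH(\Gamma)<\infty$. There is an at most countable partition of almost all of $Q$ into sets $W$ of positive volume, called \emph{pieces}, such that
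\begin{equation}\label{eq:packing}
\sum_{W\ \mathrm{minor}}|W|^{2/3}\le C\,\HH(\Gamma)\,,
\end{equation}
and such that, for every piece $W$ and every set $F$ of finite perimeter in $Q$,
\begin{equation}\label{eq:iso}
\min\{|W\cap F|,|W\setminus F|\}^{2/3}\le C_1\,\HH(W^1\cap\partial^*F\setminus\Gamma)\,.
\end{equation}
The constants are absolute.
\end{lemma}

\begin{proof}
For a Caccioppoli partition $\mathcal P$ of $Q$, let $J(\mathcal P)\subset Q$ be the union of the essential boundaries of its elements, and let $\sigma(\mathcal P):=\sum_W|W|^{2/3}$. Let $c_0$ be such that $|W|^{2/3}\le c_0P(W,Q)$ for minor sets, and put $a:=1/(4c_0)$. We call $\mathcal P$ admissible if
\[
\HH(J(\mathcal P)\setminus\Gamma)\le a\big(\sigma(\mathcal P)-|Q|^{2/3}\big).
\]
The trivial partition is admissible. For an admissible partition, let $S$ be the sum in \eqref{eq:packing}. At most one element is not minor, so
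\[
S\le2c_0\HH(J(\mathcal P))\le2c_0\big(\HH(\Gamma)+aS\big)\,.
\]
Hence $S\le4c_0\HH(\Gamma)$ and $\HH(J(\mathcal P))\le2\HH(\Gamma)$.

Start from the trivial partition. Choose $\mathcal P_{k+1}$ among the admissible refinements of $\mathcal P_k$ so that it maximizes $\sigma$ up to $2^{-k}$. By \cite[Theorem~4.19]{AFP} a subsequence converges to a Caccioppoli partition $\mathcal P$. It refines every $\mathcal P_k$, so $\sigma(\mathcal P)\ge\sigma(\mathcal P_k)$. The quantity $\HH(J(\cdot)\setminus\Gamma)$ is lower semicontinuous, as one sees by approximating $\Gamma$ from inside with compact sets. Thus $\mathcal P$ is admissible, and no admissible refinement of $\mathcal P$ has a larger value of $\sigma$.

Now split a piece $W$ into $W\cap F$ and $W\setminus F$, with volumes $0<v_1\le v_2$ in some order. The interface grows at most by $W^1\cap\partial^*F$, while $\sigma$ grows by
\[
v_1^{2/3}+v_2^{2/3}-(v_1+v_2)^{2/3}\ge\tfrac13v_1^{2/3}.
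\]
The new partition cannot be admissible. This gives \eqref{eq:iso} with $C_1=3/a$.
\end{proof}

\begin{lemma}\label{lem:potential}
Let $W$ be a piece given by Lemma~\ref{lem:partition}. Then $\diam W^1\le C|W|^{1/3}$. If $v\in GSBV^2(Q)\cap L^2(Q)$ and $J_v\cap W^1\subset\Gamma$, then the mean $v_W$ of $v$ on $W$ satisfies
\begin{equation}\label{eq:potential}
|v(x)-v_W|\le C\int_W\frac{|\nabla v(y)|}{|x-y|^2}\dd y\qquad\text{for a.e. }x\in W.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ have finite perimeter with $|W\cap F|\le|W|/2$, and let $x\in(W\cap F)^1$. Set
\[
m(r):=|W\cap F\cap B_r(x)|\,,\qquad p(r):=\HH(W^1\cap\partial^*F\cap B_r(x)\setminus\Gamma)\,.
\]
Applying \eqref{eq:iso} to $F\cap B_r(x)$ we get $m^{2/3}\le C_1(p+m')$ for a.e.\ $r$. Let $\lambda:=\min\{1,1/(6C_1)\}$ and $c:=\lambda^2/(8C_1)$. We claim that $p(r)>cr^2$ for some $r$.

Suppose not. If $m(r_0)\ge(\lambda r_0)^3$, then $C_1p\le\frac12m^{2/3}$ on $[r_0,2r_0]$. Hence $(m^{1/3})'\ge\lambda$ there, and $m(2r_0)\ge(2\lambda r_0)^3$. The starting inequality holds for small $r_0$, so $m$ is unbounded, which is absurd. The claim implies
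\[
\int_{W^1\cap\partial^*F\setminus\Gamma}|x-y|^{-2}\dd\HH(y)\ge c\,.
\]

Let $x\in W^1$ be a point of approximate continuity of $v$, and let $s_0$ be a median of $v$ on $W$. Apply the last inequality to $F=\{v>s\}$ for $s_0<s<v(x)$, integrate in $s$ and use \eqref{eq:coarea}. Doing the same for $-v$, we obtain \eqref{eq:potential} with $s_0$ in place of $v_W$.

Since $\int_W|x-y|^{-2}\dd y\le C|W|^{1/3}$, the choice of linear functions $v$ bounds the diameter. Averaging over $x$ gives $|v_W-s_0|\le C|W|^{-2/3}\int_W|\nabla v|$. By the bound on the diameter, this is controlled by the right-hand side of \eqref{eq:potential}.
\end{proof}

The Fourier transform of $k_\rho(x):=|x|^{-2}\chi_{B_\rho}(x)$ is $4\pi|\xi|^{-1}\int_0^{\rho|\xi|}t^{-1}\sin t\dd t$. Therefore, for $\psi\in L^2(\R^3)$,
\begin{equation}\label{eq:riesz}
k_\rho*\psi\in H^1(\R^3)\,,\qquad\|\nabla(k_\rho*\psi)\|_{L^2}\le C\|\psi\|_{L^2}\,,
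\end{equation}
with $C$ independent of $\rho$.

\subsection{Stable displacements in the unit ball}\label{sec:stable}

Let $\A$ be a measurable field of symmetric matrices on $B_1$, with $L^{-1}I\le\A\le LI$. Let $D\subset B_1$ be an open set, which stands for the part of the ball occupied by the body. We assume that
\begin{equation}\label{eq:D}
\text{either}\quad B_{7/8}\subset D\qquad\text{or}\qquad|B_1\setminus D|\ge\tfrac1{100}\,.
\end{equation}
Let $\mathcal V$ be the space of the functions in $GSBV^2(B_1)$ which vanish a.e.\ outside $D$. For $\gamma\in L^2(B_1;\R^3)$ we set
\[
E_\gamma(v):=\int_{B_1}\A(\nabla v+\gamma)\cdot(\nabla v+\gamma)\dd x\,.
\]
A \emph{competitor} for $z\in\mathcal V$ is a function $v\in\mathcal V$ with $\{v\ne z\}\Subset B_1$.

\begin{definition}\label{def:stable}
A function $z\in\mathcal V\cap SBV(B_1)$ is \emph{$(\gamma,\Gamma)$-stable} if $J_z\subset\Gamma$ and
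\[
E_\gamma(z)\le E_\gamma(v)+\HH(J_v\setminus\Gamma)\qquad\text{for every competitor }v\,.
\]
\end{definition}

\begin{remark}\label{rem:trunc}
Let $z\in\mathcal V\cap SBV(B_1)$ with $\HH(J_z)$ small, and suppose that $B_{7/8}\not\subset D$. The truncation $\bar z$ of Theorem~\ref{thm:poincare} is constant outside $D$. By \eqref{eq:D} it agrees with $z$ on a subset of $B_1\setminus D$ of positive measure. So $\bar z=0$ outside $D$, and $|\med z|\le C\|\nabla z\|_{L^2}$. In both cases of \eqref{eq:D}, therefore, $\bar z=0$ a.e.\ in $B_{7/8}\setminus D$, and $\|\bar z-c\|_{L^2}\le C\|\nabla z\|_{L^2}$ for a constant $c$ which is zero unless $B_{7/8}\subset D$.
\end{remark}

\section{The cost of closing an increasing family of small cracks}\label{sec:closing}

In this section $\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_N$ are Borel subsets of $B_1$, and $z_i$ is $(\gamma_i,\Gamma_i)$-stable for $i=1,\dots,N$. We write $E_i:=E_{\gamma_i}$ and $\gamma_0:=0$. No relation is assumed between the values of the functions $z_i$ near $\partial B_1$. Removing from $\Gamma_i$ the part of the $i$-th increment which lies in $B_{1/4}$, we obtain
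\[
\Gamma_i':=\Gamma_{i-1}\cup(\Gamma_i\setminus B_{1/4})\,,\qquad\Gamma_{i-1}\subset\Gamma_i'\subset\Gamma_i\,.
\]
The cost of this operation is measured by
\[
\kappa_i:=\inf\big\{E_i(v)-E_i(z_i)+2\HH(J_v\setminus\Gamma_i'):\ v\text{ is a competitor for }z_i\big\}.
\]

\begin{theorem}\label{thm:closing}
There are $\e_0\in(0,\frac14)$ and $C$, depending only on $L$, with the following property. If $0<\e\le\e_0$, $N\ge1/\e$ and
\begin{equation}\label{eq:hyp}
\HH(\Gamma_N)\le\e^{3/4},\qquad\max_iE_i(z_i)\le\e\,,\qquad\sum_{i=1}^N\|\gamma_i-\gamma_{i-1}\|_{L^2}\le\e^{1/2},
\end{equation}
then
\[
\sum_{i=1}^N\kappa_i\le C\e\,(\log N)^{13}.
\]
\end{theorem}

Parts of the ball which are almost detached may carry arbitrarily large displacements. The next lemma reduces matters to polynomially bounded ones.

\begin{lemma}\label{lem:bounded}
Let $z\in\mathcal V$ with $\|\nabla z\|_{L^1}+\HH(J_z)\le1$, and let $0<\delta<1$. There exist $w\in\mathcal V$ and a Borel set $S$ such that
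\[
\nabla w=\nabla z\,,\qquad|w|\le C\delta^{-4},\qquad J_w\subset J_z\cup S\,,\qquad\HH(S)\le\delta\,,
\]
and with the following property. For every $v\in\mathcal V$ with $v=w$ outside $B_{7/8}$ there is a competitor $\tilde v$ for $z$ such that $\nabla\tilde v=\nabla v$ and
\[
\HH\Big(J_{\tilde v}\setminus\big(J_v\cup(J_z\setminus B_{7/8})\big)\Big)\le C\delta\,\big(1+\|\nabla v\|_{L^1}\big)\,.
\]
\end{lemma}

\begin{proof}
Put $\lambda:=1/\delta$. By \eqref{eq:coarea} there is $t\in(0,\lambda)$ such that the sets
\[
F_k:=\{t+(k-1)\lambda<z\le t+k\lambda\}\,,\qquad k\in\Z\,,
\]
have finite perimeter and $S:=B_1\cap\bigcup_k\partial^*F_k\setminus J_z$ has measure at most $\delta$. Then $\sum_kP(F_k,B_1)\le4$, so that $\sum_k|F_k|^{2/3}\le C$.

Let $I$ consist of $0$ and of the indices with $|F_k|\ge\delta^3$. Then $\#I\le C\delta^{-3}$, and $O:=\bigcup_{k\notin I}F_k$ has volume at most $C\delta$. Choose a bijection $j\colon I\to\{0,\dots,\#I-1\}$ with $j(0)=0$, and define
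\[
w:=z-(k-4j(k))\lambda\ \text{ on }F_k\text{ for }k\in I\,,\qquad w:=z-k\lambda\ \text{ on }F_k\text{ for }k\notin I\,.
\]
Since $B_1\setminus D\subset F_0$, we have $w\in\mathcal V$, and the first four properties hold. Moreover $|w-4j(k)\lambda|\le\lambda$ on $F_k$ for $k\in I$.

Given $v$, use \eqref{eq:coarea} to choose $s\in(\lambda,3\lambda)$ such that the essential boundaries of the sets $\{v>s+4l\lambda\}$, $l\in\Z$, have total measure at most $\delta\|\nabla v\|_{L^1}$ outside $J_v$. For $k\in I$, let
\[
v':=v+(k-4j(k))\lambda\quad\text{on }\{s-4\lambda<v-4j(k)\lambda\le s\}\,,
\]
and let $v':=v$ elsewhere. Then $v'\in\mathcal V$, $\nabla v'=\nabla v$, and $v'=z$ outside $B_{7/8}\cup O$. We obtain $\tilde v$ by gluing $v'$ to $z$ along a sphere of radius between $7/8$ and $15/16$, as in \eqref{eq:glue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
By \eqref{eq:hyp} we have $\|\nabla z_i\|_{L^2}^2\le C\e$. We fix $\zeta\in C_c^\infty(B_{1/2};[0,1])$ with $\zeta=1$ in $B_{1/3}$, and the parameters
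\[
M:=\lceil\log_2N\rceil\,,\qquad\delta:=N^{-3},\qquad m:=N^{-27},\qquad\nu:=N^{-29}.
\]
The proof consists of five steps.

\smallskip
{\bf Step 1: reductions.} Let $c$ be the constant of Remark~\ref{rem:trunc} for $z_i$. Glue $c+(1-\zeta)(\bar z_i-c)$ to $z_i$ along a sphere of radius between $3/4$ and $7/8$. The result is a competitor with energy at most $C\e$. Its jump set outside $\Gamma_i'$ has measure at most $C\e^{9/8}$. Hence
\begin{equation}\label{eq:static}
\kappa_i\le C\e\qquad\text{for every }i\,.
\end{equation}

Let $w_i$ and $S_i$ be given by Lemma~\ref{lem:bounded} for $z_i$, and put $S:=\bigcup_iS_i$. Then
\begin{equation}\label{eq:S}
\HH(S)\le N^{-2}\le2^{1-M}\e\,,\qquad m\int_{B_1}w_i^2\dd x\le C\delta\,.
\end{equation}

\smallskip
{\bf Step 2: the cuts.} Let $\Lambda$ be an integer depending only on $L$, to be fixed in Step~4. Divide $B_{3/4}\setminus B_{1/2}$ into $\Lambda M^2$ concentric shells of equal thickness $10\rho$, so that $\rho^{-1}\le CM^2$. Going inwards, group the shells into \emph{zones} $1,\dots,M$, each made of $\Lambda M$ consecutive shells.

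Cover $B_{3/4}$ with a grid of cubes of diameter $\rho$, and apply Lemma~\ref{lem:partition} in each cube with the crack $\Gamma_N\cup S$. For $1\le n\le M$ we call a piece \emph{$n$-thin} if it is minor and
\[
|W|^{1/3}\le h_n:=2^{-n}\e^{1/4}.
\]
The other pieces are \emph{$n$-thick}. There are at most $C\rho^{-3}$ pieces which are not minor. So \eqref{eq:packing} and Lemma~\ref{lem:potential} give
\begin{gather*}
\sum_{W\ n\text{-thin}}|W|\le Ch_n\e^{3/4}=C2^{-n}\e\,,\\
\sum_{W\ n\text{-thick}}\diam W^1\le C\frac{\e^{3/4}}{h_n}+\frac C{\rho^2}\le CM^42^n.
\end{gather*}

We average over radii. In each shell of zone $n$ we find a sphere $\partial B_s$, within distance $\rho$ of the middle sphere of the shell, with two properties:
\begin{itemize}
\item the set of the points of $\partial B_s$ which belong to $W^1$ for no $n$-thick piece $W$ has measure at most $CM^22^{-n}\e$; we call this set the \emph{cut} of the shell;
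\item at most $CM^62^n$ of the $n$-thick pieces satisfy $W^1\cap\partial B_s\ne\emptyset$; we call them the \emph{marked} pieces of the shell.
\end{itemize}
A marked piece, together with its cube, lies inside the shell. If $W$ is marked, then $W^1$ meets no cut, and $|W|\ge N^{-4}/C$.

For $1\le n\le M$ let $\Sigma_n$ be the union of $S$ and of the cuts of the zones $n,\dots,M$. Let $\Sigma_0:=\Sigma_1\cup\partial B_{3/4}$. These sets decrease with $n$ and do not depend on $i$. With $e_n:=M^32^{-n}\e$, by \eqref{eq:S} we have
\begin{equation}\label{eq:cuts}
\HH(\Sigma_n)\le Ce_n\quad(1\le n\le M)\,,\qquad\delta\le Ce_n\quad(0\le n\le M)\,.
\end{equation}

\smallskip
{\bf Step 3: auxiliary minimum problems.} We use the scalar product
\[
\langle v,\varphi\rangle_U:=\int_U(\A\nabla v\cdot\nabla\varphi+mv\varphi)\dd x
\]
and its norm $\|\cdot\|_U$, and we omit $U$ when $U=B_1$. For a ball $U\subset B_1$, let $H(U,\Gamma)$ be the space of the functions $v\in GSBV^2(U)\cap L^2(U)$ which vanish a.e.\ outside $D$ and satisfy $J_v\subset\Gamma$. By Subsection~\ref{sec:sbv} it is a Hilbert space when $\HH(\Gamma)<\infty$.

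Fix $i$. Let $H_n$ and $H_n'$ be the subspaces of $H(B_1,\Gamma_i\cup\Sigma_n)$ and of $H(B_1,\Gamma_i'\cup\Sigma_n)$ made of the functions which vanish outside $B_{7/8}$. Let $u_n$ and $u_n'$ be the minimizers of
\[
\mathcal E(v):=E_i(v)+m\int_{B_1}v^2\dd x
\]
on the affine spaces $(1-\zeta)w_i+H_n$ and $(1-\zeta)w_i+H_n'$, respectively. The first of these spaces contains $w_i$.

Whenever one of these affine spaces is contained in another, the difference of the two minimizers is orthogonal to the smaller linear space, and its squared norm is the difference of the minimum values. In particular
\[
R_{i,n}:=\mathcal E(u_n')-\mathcal E(u_n)=\|u_n'-u_n\|^2.
\]

By \eqref{eq:S}, $\mathcal E(u_n)\le\mathcal E(w_i)\le E_i(z_i)+C\delta$. The function $z_i+u_n-w_i$ is a competitor for $z_i$ with the same gradient as $u_n$. So stability gives $\mathcal E(u_n)\ge E_i(z_i)-\HH(\Sigma_n)$. Using this and \eqref{eq:cuts} for $n\ge1$, and $\mathcal E(u_1)\le\e+C\delta$ for $n=0$, we obtain
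\begin{equation}\label{eq:cutenergy}
\|u_{n+1}-u_n\|^2\le Ce_n\qquad(0\le n<M)\,.
\end{equation}
Next we apply Lemma~\ref{lem:bounded} with $v=u_n'$. Since $\mathcal E(u_n')\le E_i(z_i)+R_{i,n}+C\delta$ and $\|\nabla u_n'\|_{L^1}\le C(1+R_{i,n}^{1/2})$, we get
\begin{equation}\label{eq:kappaR}
\kappa_i\le2R_{i,n}+Ce_n\qquad(1\le n\le M)\,.
\end{equation}

For $n=0$ the problems inside and outside $B_{3/4}$ are independent, and outside they are the same for $u_0$ and $u_0'$. Identify $v$ with $(\A^{1/2}\nabla v,m^{1/2}v)\in L^2(B_{3/4};\R^4)$. Let $P_i$ and $P_i'$ be the orthogonal projections onto $H(B_{3/4},\Gamma_i\cup\Sigma_1)$ and $H(B_{3/4},\Gamma_i'\cup\Sigma_1)$. Then
\[
R_{i,0}=\big\|(P_i-P_i')(\A^{1/2}\gamma_i,0)\big\|_{L^2}^2\,.
\]
The projections $P_i-P_i'$ are mutually orthogonal. We write $\gamma_i=\sum_{j\le i}(\gamma_j-\gamma_{j-1})$ and use the inequalities of Minkowski and Bessel together with \eqref{eq:hyp}. This gives
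\begin{equation}\label{eq:R0}
\sum_iR_{i,0}\le L\e\,.
\end{equation}

To pass from $n$ to $n+1$ we introduce, for $0\le n<M$, the number
\[
c_{i,n}:=\sup\big\{\langle x,y\rangle:\ x\in H_{n+1},\ y\in H_n',\ y\perp H_{n+1}',\ \|x\|\le1,\ \|y\|\le1\big\}\in[0,1]\,.
\]
The functions $x:=u_{n+1}'-u_{n+1}\in H_{n+1}$ and $y:=u_{n+1}'-u_n'\in H_n'$ satisfy $y\perp H'_{n+1}$ and
\[
x-y=(u_n'-u_n)-(u_{n+1}-u_n)\,.
\]
The first bracket is orthogonal to $y$ and the second to $x$. Taking scalar products with $x$ and with $y$ we find
\[
\|x\|\le c_{i,n}\|y\|+\|u_n'-u_n\|\,,\qquad\|y\|\le c_{i,n}\|x\|+\|u_{n+1}-u_n\|\,.
\]
Together with \eqref{eq:cutenergy}, this yields
\begin{equation}\label{eq:recursion}
(1-c_{i,n}^2)\,R_{i,n+1}^{1/2}\le R_{i,n}^{1/2}+Cc_{i,n}\,e_n^{1/2}.
\end{equation}

\smallskip
{\bf Step 4: summation in $i$.} We claim that
\begin{equation}\label{eq:angles}
\sum_{i=1}^Nc_{i,n}^2\le CM^82^n\qquad(0\le n<M)\,.
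\end{equation}
Let $U$ be the open ball bounded by the outer sphere of zone $n+1$, so that $\Sigma_n\cap U=\Sigma_{n+1}\cap U$. Let $W_1,\dots,W_k$ be the marked pieces of that zone; their number is $k\le CM^72^n$. Put $\ell(v):=(v_{W_1},\dots,v_{W_k})$ and
\[
V_i:=H(U,\Gamma_i\cup\Sigma_{n+1})\,,\qquad V_i':=H(U,\Gamma_i'\cup\Sigma_{n+1})\,.
\]
For $q\in\R^k$, let $T_iq\in V_i$ and $T_i'q\in V_i'$ represent the functional $q\cdot\ell$ on these spaces. Then $T_i'q$ is the orthogonal projection of $T_iq$ on $V_i'$. Define symmetric matrices by
\[
G_iq\cdot q:=\|T_iq\|_U^2+\nu|q|^2,\qquad G_i'q\cdot q:=\|T_i'q\|_U^2+\nu|q|^2.
\]
Since the spaces increase, $\nu I\le G_1'\le G_1\le G_2'\le\dots\le G_N$. The diagonal entries of $G_N$ are at most $\nu+\max_j(m|W_j|)^{-1}\le CN^{31}$. By Hadamard's inequality, the numbers $\Delta_i:=\det G_i/\det G_i'\ge1$ satisfy
\begin{equation}\label{eq:det}
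\sum_i\log\Delta_i\le\log\frac{\det G_N}{\nu^k}\le Ck\log N\,.
\end{equation}
All eigenvalues of $(G_i')^{-1}G_i$ are at least one, hence $G_i\le\Delta_iG_i'$.

Fix $i$, and let $x,y$ be as in the definition of $c_{i,n}$. The restriction of $y$ to $U$ lies in $V_i'$ and is orthogonal to the compactly supported elements of $V_i'$. Set
\[
q:=(G_i')^{-1}\ell(y)\,,\qquad y_0:=y-T_i'q\,.
\]
We have $G_i'q\cdot q=\langle T_i'q,y\rangle_U\le(G_i'q\cdot q)^{1/2}$ and $G_i'q=\ell(T_i'q)+\nu q$. Therefore
\begin{equation}\label{eq:q}
G_i'q\cdot q\le1\,,\qquad\|y_0\|_U\le2\,,\qquad\ell(y_0)=\nu q\,,\qquad|\ell(y_0)|\le\nu^{1/2}.
\end{equation}
Moreover
\begin{equation}\label{eq:y0}
\langle y_0,\varphi\rangle_U=-q\cdot\ell(\varphi)\qquad\text{for every compactly supported }\varphi\in V_i'\,.
\end{equation}

We show that $y_0$ decays across the zone. Let $Y=B_{s_+}\setminus\overline B_{s_-}$ be one of its shells, and let $\partial B_s$ be the sphere selected in $Y$. Let $Y_0$ be the closed $\rho$-neighbourhood of $\partial B_s$. Let $\chi\ge0$ be a cut-off function which equals $1$ on $Y_0$, is supported within distance $2\rho$ of $\partial B_s$, and satisfies $|\nabla\chi|\le1/\rho$. With $C$ the constant in \eqref{eq:potential}, put
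\[
b:=C\,k_\rho*\big(|\nabla y_0|\chi_{Y_0}\big)+\nu^{1/2}\chi\,.
\]
This function is supported in $Y$. By \eqref{eq:potential} and \eqref{eq:q}, $|y_0|\le b$ a.e.\ on the marked pieces of $Y$. By \eqref{eq:riesz},
\[
\|\nabla b\|_{L^2}^2\le C\|y_0\|_Y^2+C\nu\rho^{-2}.
\]
Consider the function
\[
\varphi:=\operatorname{sign}(y_0)\,(|y_0|-b)^+\,\chi_{B_s}\,.
\]
It vanishes a.e.\ on the marked pieces of $Y$, so on $\partial B_s$ it jumps only inside the cut. Thus $\varphi\in V_i'$, and it has compact support in $U$. It equals $y_0$ in $B_{s_-}$, and
\[
|\varphi|\le|y_0|\,,\qquad|\nabla\varphi|\le|\nabla y_0|+|\nabla b|\,.
\]
The mean $\varphi_{W_j}$ equals $\nu q_j$ if $W_j\subset B_{s_-}$, and it is zero otherwise. Hence \eqref{eq:y0} gives $\langle y_0,\varphi\rangle_U\le0$, and so
\[
\|y_0\|_{B_{s_-}}^2\le\|y_0\|_Y\|\varphi\|_Y\le C_2\|y_0\|_Y^2+CN^{-28}.
\]
Here $C_2$ depends on $L$ but not on $\Lambda$. Filling the hole, with $\vartheta:=C_2/(1+C_2)$ we get
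\[
\|y_0\|_{B_{s_-}}^2\le\vartheta\,\|y_0\|_{B_{s_+}}^2+CN^{-28}.
\]
We now fix $\Lambda$ so that $\vartheta^\Lambda\le2^{-28}$. Iterating over the $\Lambda M$ shells of the zone, we arrive at
\begin{equation}\label{eq:SV}
\|y_0\|_{B_{1/2}}^2\le CN^{-28}.
\end{equation}

The function $(1-\zeta)x$ belongs to $H_{n+1}'$, and its restriction to $U$ belongs to $V_i'$. It is therefore orthogonal to $y$ and, in $U$, to $T_i'q-T_iq$. Also $\langle T_iq,\zeta x\rangle_U=q\cdot\ell(\zeta x)=0$, because the marked pieces lie outside $B_{1/2}$. Consequently
\[
\langle y,x\rangle=\langle y,\zeta x\rangle_U=\langle y_0,\zeta x\rangle_U+\langle T_i'q-T_iq,x\rangle_U\,.
\]
Since $\|\zeta x\|^2\le C/m=CN^{27}$, by \eqref{eq:SV} the first term on the right is at most $CN^{-1/2}$. For the second term we use
\[
\|T_i'q-T_iq\|_U^2=(G_i-G_i')q\cdot q\le\Delta_i-1\,.
\]
As $c_{i,n}\le1$, it follows that
\[
c_{i,n}^2\le2\min\{1,\Delta_i-1\}+\frac CN\le3\log\Delta_i+\frac CN\,.
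\]
The claim \eqref{eq:angles} now follows from \eqref{eq:det}.

\smallskip
{\bf Step 5: conclusion.} For each $i$, let $n(i)$ be the first $n\in\{0,\dots,M-1\}$ with $c_{i,n}^2\ge1/(2M)$. If there is none, let $n(i):=M$. Then $\prod_{n<n(i)}(1-c_{i,n}^2)\ge1/2$, and \eqref{eq:recursion} gives
\[
R_{i,n(i)}\le8R_{i,0}+CM\sum_{n<M}c_{i,n}^2e_n\,.
\]
If $n(i)<M$, we also have $e_{n(i)}\le2Mc_{i,n(i)}^2e_{n(i)}$. We use \eqref{eq:kappaR} with $n=n(i)$ when $n(i)\ge1$, and \eqref{eq:static} when $n(i)=0$. In all cases
\[
\kappa_i\le16R_{i,0}+CM\sum_{n<M}c_{i,n}^2e_n+Ce_M\,.
\]
Finally we sum over $i$, using \eqref{eq:R0}, \eqref{eq:angles} and $N\le2^M$:
\[
\sum_i\kappa_i\le C\e+CM\sum_{n<M}M^82^n\cdot M^32^{-n}\e+CM^3\e\le CM^{13}\e\,.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:dim}
In dimension $d$, the pieces smaller than $h$ still meet a typical sphere in a set of measure of order $h$. The number of larger pieces on the sphere, however, is of order $h^{2-d}$. The product is bounded only for $d\le3$, and this is where the dimension is essential. The quadratic structure of the energy is used in Steps~3 and~4.
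\end{remark}

\section{Strong solutions of the quasistatic evolution problem}\label{sec:strong}

\subsection{Assumptions on the evolution}\label{sec:assump}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. Let $\partial_D\Omega$ be a relatively open subset of $\partial\Omega$, and put $\Omega_D:=\Omega\cup\partial_D\Omega$. Let $\A$ be a continuous field of symmetric matrices on $\R^3$ with $L^{-1}I\le\A\le LI$. For vector fields we write
\[
(\xi,\xi')_\A:=\int_\Omega\A\xi\cdot\xi'\dd x\,,\qquad\|\xi\|_\A^2:=(\xi,\xi)_\A\,.
\]
The loading is a function $g\in W^{1,1}(0,T;H^1(\R^3))$. We denote by $\mathcal A(t)$ the set of the functions $v$ with $\nabla v\in L^2$ such that $v-g(t)$ belongs to $SBV(\R^3)$ and vanishes a.e.\ outside $\Omega$. Jumps on the traction-free part $\partial\Omega\setminus\partial_D\Omega$ are not counted, so for these functions $J_v$ stands for $J_v\cap\Omega_D$. Finally, $K_0$ is a relatively closed subset of $\Omega_D$, possibly empty, which represents the crack present before loading.

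\begin{definition}\label{def:evolution}
A \emph{weak quasistatic evolution} issuing from $K_0$ is a family $(u(t),\Gamma(t))$, $t\in[0,T]$, with the following properties.
\begin{itemize}
\item[(E1)] The $\Gamma(t)$ are Borel subsets of $\Omega_D$ of finite $\HH$ measure, which contain $K_0$ and increase with $t$. Moreover $u(t)\in\mathcal A(t)$ and $J_{u(t)}\subset\Gamma(t)$.
\item[(E2)] For every $t$ and every $v\in\mathcal A(t)$,
\[
\|\nabla u(t)\|_\A^2\le\|\nabla v\|_\A^2+\HH(J_v\setminus\Gamma(t))\,.
\]
\item[(E3)] For $0\le s<t\le T$,
\[
\|\nabla u(t)\|_\A^2+\HH(\Gamma(t)\setminus\Gamma(s))=\|\nabla u(s)\|_\A^2+2\int_s^t(\nabla u(\sigma),\nabla\dot g(\sigma))_\A\dd\sigma\,.
\]
\item[(E4)] For every $v\in\mathcal A(0)$,
\[
\|\nabla u(0)\|_\A^2+\HH(\Gamma(0)\setminus K_0)\le\|\nabla v\|_\A^2+\HH(J_v\setminus K_0)\,.
\]
\end{itemize}
\end{definition}

Condition (E4) covers both a global minimizer as initial state ($K_0=\emptyset$) and a closed initial crack ($K_0=\Gamma(0)$, in which case it is part of (E2)). For $\A=I$, $K_0=\emptyset$ and bounded $g$, a weak evolution exists by \cite[Theorem~1.1]{FL}. Truncating $v-g(t)$, one sees that (E2) and (E4) also hold when this difference is only a $GSBV^2$ function.

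To reach the Dirichlet boundary we will use the additional assumption
\begin{equation}\label{eq:H}
\partial_D\Omega\text{ is of class }C^1,\qquad\|\nabla g(0)\|_{L^\infty}+\int_0^T\|\nabla\dot g\|_{L^\infty}\dd t<\infty\,.
\end{equation}
If \eqref{eq:H} holds we set $\Omega_*:=\Omega_D$ and $\hat g:=g$. Otherwise we set $\Omega_*:=\Omega$ and $\hat g:=0$. In both cases $G$ denotes the quantity in \eqref{eq:H} computed for $\hat g$. A ball is \emph{admissible} if its closure does not meet the closed set $K_0\cup(\partial\Omega\setminus\Omega_*)$.

From now on we fix a weak evolution and a time $t\in[0,T]$, and we let $\mu$ be the restriction of $\HH$ to $\Gamma(t)$. No constant below depends on $t$. For $N\ge2$ choose times $0=t_1\le\dots\le t_N=t$ which divide $\int_0^t\|\nabla\dot g\|_\A\dd\sigma$ into $N-1$ equal parts. Put $u_i:=u(t_i)$, $\Gamma_i:=\Gamma(t_i)$ and $\Gamma_0:=K_0$. For an admissible ball $B$ we define the \emph{deviation from incremental minimality}
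\begin{multline*}
\Dev_N(B):=\sum_{i=1}^N\sup_v\Big\{\HH(B\cap\Gamma_i\setminus\Gamma_{i-1})-\HH(B\cap J_v\setminus\Gamma_{i-1})\\
+\|\nabla u_i\|_\A^2-\|\nabla v\|_\A^2-\|\nabla v-\nabla u_i\|_\A^2\Big\}.
\end{multline*}
Here $v$ ranges over the functions such that $v-u_i$ belongs to $GSBV^2(B)$, has compact support in $B$ and vanishes a.e.\ outside $\Omega$. Each supremum is nonnegative, as the choice $v=u_i$ shows.

\begin{lemma}\label{lem:dev}
There is a constant $C_*$, depending on the evolution, such that
\[
\sum_B\Dev_N(B)\le C_*N^{-1/2}
\]
for every $N\ge2$ and every finite family of disjoint admissible balls.
\end{lemma}

\begin{proof}
For $i\ge2$ let $a_i:=\HH(\Gamma_i\setminus\Gamma_{i-1})$, and let $\lambda$ be the common value of the integrals $\int_{t_{i-1}}^{t_i}\|\nabla\dot g\|_\A\dd\sigma$. Take $\sigma\in[t_{i-1},t_i]$, and write $u_i=u(\sigma)+\psi+\varphi$ with $\psi:=g(t_i)-g(\sigma)$.

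Since $J_\varphi\subset\Gamma_i$, the Euler equation for (E2) at time $t_i$ gives $(\nabla u_i,\nabla\varphi)_\A=0$. Then (E2) at time $\sigma$, tested with $u(\sigma)+\varphi$, gives
\[
0\le2(\nabla u(\sigma),\nabla\varphi)_\A+\|\nabla\varphi\|_\A^2+a_i=\|\nabla\psi\|_\A^2-\|\nabla\psi+\nabla\varphi\|_\A^2+a_i\,.
\]
Hence $\|\nabla u_i-\nabla u(\sigma)\|_\A\le a_i^{1/2}+\lambda$.

Now let $v$ be a competitor at time $t_i$. We test (E2) at time $t_{i-1}$ with $v-g(t_i)+g(t_{i-1})$ and insert the result in (E3):
\begin{align*}
\|\nabla u_i\|_\A^2+a_i-\|\nabla v\|_\A^2-\HH(J_v\setminus\Gamma_{i-1})
&\le2\int_{t_{i-1}}^{t_i}(\nabla u(\sigma)-\nabla v,\nabla\dot g)_\A\dd\sigma+\lambda^2\\
&\le\|\nabla v-\nabla u_i\|_\A^2+2\lambda a_i^{1/2}+4\lambda^2.
\end{align*}
For $i=1$ the left-hand side, with $a_1:=\HH(\Gamma_1\setminus\Gamma_0)$, is nonpositive by (E4).

We apply this to a function $v$ obtained by modifying $u_i$ independently in each ball of the family. Outside the balls we have $J_v\subset\Gamma_i$. So the sum over the balls of the $i$-th suprema is at most $2\lambda a_i^{1/2}+4\lambda^2$ for $i\ge2$, and it is zero for $i=1$. The conclusion follows from the Cauchy--Schwarz inequality, since $\sum_ia_i\le\HH(\Gamma(T))$ and $N\lambda\le2\int_0^T\|\nabla\dot g\|_\A\dd\sigma$.
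\end{proof}

\subsection{A decay lemma}\label{sec:decay}

Let $F$ be a relatively open subset of $\overline\Omega$ with $\overline F\subset\Omega_*\setminus K_0$. For $x\in F$, $r>0$ and $s\in[0,t]$ we rescale to the unit ball by setting
\begin{equation}\label{eq:scaling}
\begin{gathered}
D:=B_1\cap\frac{\Omega-x}r\,,\qquad z(y):=r^{-1/2}\big(u(s)-\hat g(s)\big)(x+ry)\,,\\
\gamma(y):=r^{1/2}\nabla\hat g(s)(x+ry)\,\chi_D(y)\,.
\end{gathered}
\end{equation}
The cracks and the coefficients are rescaled accordingly. Bulk and surface energies are then both divided by $r^2$.

There is $r_F>0$ such that, for $x\in F$ and $r\le r_F$, the ball $B_r(x)$ is admissible and \eqref{eq:D} holds. By (E2), $z$ is then stable with respect to $\gamma$ and to the rescaled $\Gamma(s)$. Put
\[
\mathcal D(x,r):=\sup_{0\le s\le t}\int_{B_r(x)\cap\Omega}\A\nabla u(s)\cdot\nabla u(s)\dd y\,.
\]
Comparing $z$ with $z\chi_{B_1\setminus B_\rho}$ and letting $\rho\uparrow1$, we obtain, after reducing $r_F$,
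\begin{equation}\label{eq:upper}
\mathcal D(x,r)\le4\pi r^2+5LG^2r^3\le16r^2.
\end{equation}

\begin{lemma}[Decay estimate]\label{lem:decay}
There exist $\tau\in(0,\frac1{16})$, depending only on $L$, and $\eta\in(0,1)$, depending also on $F$ and on the data, with the following property. Let $x\in F$, $0<\e\le16$ and $r\le\eta\e$, and suppose that
\begin{equation}\label{eq:small}
\mathcal D(x,r)\le\e r^2,\qquad\mu(B_r(x))\le\eta\,\e^{3/4}r^2.
\end{equation}
Then
\begin{equation}\label{eq:bulkdecay}
\mathcal D(x,\tau r)\le\tfrac12\e\,(\tau r)^2.
\end{equation}
If in addition $\e\le\e_0$ and $N\ge1/\e$, then
\begin{equation}\label{eq:crackdecay}
\mu(B_{r/4}(x))\le C\e r^2(\log N)^{13}+\Dev_N(B_r(x))\,.
\end{equation}
\end{lemma}

\begin{proof}
We require $16\eta\le r_F$ and $5G^2\eta\le1$.

\smallskip
{\bf Step 1: the crack.} Apply \eqref{eq:scaling} at the times $t_1,\dots,t_N$, and keep the notation $\Gamma_i$ for the rescaled cracks in $B_1$. Then $\Gamma_0=\emptyset$ and \eqref{eq:hyp} holds. Let $d_i$ be the $i$-th term of $r^{-2}\Dev_N(B_r(x))$.

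Take a competitor $v$ for $z_i$, and write
\[
\sigma:=\HH(J_v\setminus\Gamma_i')\,,\qquad X:=\int_{B_1}\A\nabla(v-z_i)\cdot\nabla(v-z_i)\dd y\,.
\]
By the definition of $d_i$,
\[
\HH(\Gamma_i\setminus\Gamma_i')\le\sigma+E_i(v)-E_i(z_i)+X+d_i\,.
\]
Testing the stability of $z_i$ with $(v+z_i)/2$, we get $X\le2(E_i(v)-E_i(z_i))+4\sigma$. Hence $\HH(\Gamma_i\setminus\Gamma_i')\le3\kappa_i+d_i$. The sets $\Gamma_i\setminus\Gamma_i'$ partition $\Gamma_N\cap B_{1/4}$, so \eqref{eq:crackdecay} follows from Theorem~\ref{thm:closing}.

\smallskip
{\bf Step 2: the bulk energy.} We use the blow-up argument of \cite{DCL}. Suppose that \eqref{eq:bulkdecay} fails along a sequence $\eta_j\to0$, with points $x_j$, radii $r_j$, numbers $\e_j$ and times $s_j$. Let $D_j,z_j,\gamma_j$ be given by \eqref{eq:scaling}, and put $v_j:=\e_j^{-1/2}z_j$. Then $\e_j^{-1/2}\gamma_j\to0$ uniformly, $\|\nabla v_j\|_{L^2}\le C$ and $\HH(J_{v_j})\to0$.

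Along a subsequence, the rescaled coefficients converge uniformly to a constant matrix $\A_0$. The rescaled domains converge to a set $\Pi$, which is $\R^3$ or an open half-space with $0\in\overline\Pi$; here we use \eqref{eq:H} if $\Omega_*\ne\Omega$. By Theorem~\ref{thm:poincare}, $\bar v_j-\med v_j\to v\in H^1(B_1)$ in $L^2$. The limit $v$ is constant outside $\Pi$.

The set $\omega_j:=\{\bar v_j\ne v_j\}$ satisfies $|\omega_j|\le C(\eta_j\e_j^{3/4})^{3/2}=o(\e_j)$. Glue $\e_j^{1/2}\bar v_j$ to $z_j$ along a sphere of radius between $3/4$ and $7/8$. By Remark~\ref{rem:trunc} this gives a competitor, and stability yields $\int_{\omega_j\cap B_{3/4}}|\nabla v_j|^2\dd y\to0$. In other words,
\begin{equation}\label{eq:strongtrunc}
\nabla v_j-\nabla\bar v_j\to0\qquad\text{in }L^2(B_{3/4})\,.
\end{equation}
Passing to the limit in the Euler equation, we find $\operatorname{div}(\A_0\nabla v)=0$ in $\Pi\cap B_{3/4}$. By the interior and boundary estimates for this equation, $v$ is $C$-Lipschitz in $B_{1/8}$.

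Let $c_j:=\med v_j+v(0)$ if $B_{2\tau}\subset D_j$, and $c_j:=0$ otherwise. We may assume that the same case occurs for all $j$. In both cases $\bar v_j-c_j$ converges in $L^2$ to a function which differs from $v$ by a constant and vanishes at some point of $\overline B_{2\tau}$.

Test the Euler equation with $\chi^2(\bar v_j-c_j)$, where $\chi$ is a cut-off function between $B_\tau$ and $B_{2\tau}$. Using \eqref{eq:strongtrunc}, we get
\[
\limsup_j\int_{B_\tau}|\nabla v_j|^2\dd y\le\frac C{\tau^2}\lim_j\int_{B_{2\tau}}|\bar v_j-c_j|^2\dd y\le C\tau^3.
\]
Therefore $\tau^2/2\le C\tau^3$, with $C$ depending only on $L$. This is a contradiction if $\tau$ is chosen small enough.
\end{proof}

\subsection{Density lower bound}\label{sec:density}

We now iterate Lemma~\ref{lem:decay}, with a number of time steps which grows very quickly as the radius decreases.

\begin{theorem}[Density lower bound]\label{thm:density}
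There is $\beta>0$, depending only on $L$, with the following property. For every $F$ as above there are positive constants $r_0,\theta_0,C_F$, independent of $t$, such that for $r\le r_0$ and $\theta\le\theta_0$ the set
\[
\big\{x\in F\cap\spt\mu:\ \mu(\overline B_r(x))<\theta r^2\big\}
\]
can be covered by at most $C_F\,r^{-2}\exp(-\theta^{-\beta})$ closed balls of radius $2r$. In particular, for all sufficiently small $r$,
\begin{equation}\label{eq:logbound}
\mu(\overline B_r(x))\ge r^2\,(3|\log r|)^{-1/\beta}\qquad\text{for every }x\in F\cap\spt\mu\,.
\end{equation}
\end{theorem}

\begin{proof}
Let $r_0:=\eta$ and $r\le r_0$. For $k\ge0$ set
\[
\rho_k:=\tau^kr\,,\qquad\e_k:=2^{4-k},\qquad N_k:=\lfloor\exp(2^{k/60})\rfloor\,.
\]
Then $\rho_k\le\eta\e_k$. Let $k_0$ be the largest integer with $\theta\le\eta(\tau^2/2)^{k_0}$. If $\theta_0$ is small, then $k_0$ is so large that for all $k\ge k_0$
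\begin{equation}\label{eq:k0}
\e_k\le\e_0\,,\qquad N_k\ge1/\e_k\,,\qquad C\e_k(\log N_k)^{13}+\e_k\le\eta\,\tau^2\e_{k+1}^{3/4}\,.
\end{equation}
Here $C$ is the constant in \eqref{eq:crackdecay}, and the last condition can be met because $1-\frac{13}{60}>\frac34$.

For $k\ge k_0$ define
\[
X_k:=\big\{x\in F:\ \Dev_{N_k}(B_{\rho_k}(x))>\e_k\rho_k^2\big\}.
\]
By Lemma~\ref{lem:dev}, a disjoint family of balls of radius $\rho_k$ centred in $X_k$ has at most $C_*N_k^{-1/2}\e_k^{-1}\rho_k^{-2}$ elements. Take a maximal such family for each $k$. Then $\bigcup_{k\ge k_0}X_k$ is contained in a union $X$ of closed balls of radius $2r$, whose number is at most
\[
C_*r^{-2}\sum_{k\ge k_0}\Big(\frac2{\tau^2}\Big)^kN_k^{-1/2}\le C_Fr^{-2}\exp\big(-\tfrac142^{k_0/60}\big)\le C_Fr^{-2}\exp(-\theta^{-\beta})\,.
\]
The last inequality holds for $\beta$ small, depending on $\tau$, after reducing $\theta_0$. The number of balls is finite, so $X$ is closed.

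The set
\[
U:=\{x\in F\setminus X:\ \mu(\overline B_r(x))<\theta r^2\}
\]
is relatively open in $\overline\Omega$. We claim that for $x\in U$ and every $k\ge0$
\begin{equation}\label{eq:induction}
\mathcal D(x,\rho_k)\le\e_k\rho_k^2\,,\qquad\mu(B_{\rho_k}(x))\le\eta\,\e_k^{3/4}\rho_k^2\,.
\end{equation}
The first inequality holds for $k=0$ by \eqref{eq:upper}. The second holds for all $k\le k_0$ by the choice of $k_0$. Assume \eqref{eq:induction} for some $k$. The first inequality for $k+1$ is then \eqref{eq:bulkdecay}. If $k\ge k_0$, the second inequality for $k+1$ follows from \eqref{eq:crackdecay} and \eqref{eq:k0}, because $x\notin X_k$. This proves the claim.

By \eqref{eq:induction}, $\mu$ has zero $2$-dimensional density at every point of $U$. On the other hand, the upper density of $\mu$ is positive $\mu$-almost everywhere \cite[Section~2.9]{AFP}. Hence $\mu(U)=0$. Since $U$ is relatively open in $\overline\Omega$, it does not meet $\spt\mu$. This proves the covering statement.

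For $\theta=(3|\log r|)^{-1/\beta}$ the number of balls is at most $C_Fr$. It is less than one for small $r$, which gives \eqref{eq:logbound}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $(u(t),\Gamma(t))$ be a weak quasistatic evolution in $\Omega\subset\R^3$, in the sense of Definition~\ref{def:evolution}. There is an increasing family of relatively closed sets $K(t)\subset\Omega_*$ such that, for every $t\in[0,T]$,
\begin{equation}\label{eq:closed}
\HH\Big(K(t)\,\triangle\,\big(\Gamma(t)\cap\Omega_*\big)\Big)=0\,.
\end{equation}
Moreover $u(t)\in H^1_{\rm loc}(\Omega\setminus K(t))$, and $\operatorname{div}(\A\nabla u(t))=0$ in this open set.

If \eqref{eq:H} holds, so that $\Omega_*=\Omega_D$, then $(u(t),K(t))$ is a strong evolution. That is, $u(t)=g(t)$ on $\partial_D\Omega\setminus K(t)$, the energy balance {\rm(E3)} holds with $K(\cdot)$ in place of $\Gamma(\cdot)$, and
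\begin{equation}\label{eq:strongmin}
\int_{\Omega\setminus K(t)}\A\nabla u(t)\cdot\nabla u(t)\dd x+\HH(K(t))\le\int_{\Omega\setminus K}\A\nabla v\cdot\nabla v\dd x+\HH(K)
\end{equation}
for every relatively closed set $K$ with $K(t)\subset K\subset\Omega_D$ and every $v\in H^1(\Omega\setminus K)$ with $v=g(t)$ on $\partial_D\Omega\setminus K$.

In particular, for $\A=I$, $K_0=\emptyset$ and bounded $g$, a strong evolution exists whenever \eqref{eq:H} holds.
\end{theorem}

\begin{proof}
Fix $t$, let $\mu$ be as above, and define $K(t):=\Omega_*\cap(K_0\cup\spt\mu)$. These sets are relatively closed and increase with $t$, and $\HH(\Gamma(t)\cap\Omega_*\setminus K(t))=0$.

At $\HH$-almost every point outside $\Gamma(t)$ the density of $\mu$ is zero \cite[Section~2.9]{AFP}. Also $K_0\subset\Gamma(t)$, and $\Omega_*\setminus K_0$ is a countable union of sets $F$ as above. To prove \eqref{eq:closed} it therefore suffices to show that
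\[
Z:=\Big\{x\in F\cap\spt\mu:\ \lim_{r\to0}r^{-2}\mu(\overline B_r(x))=0\Big\}
\]
is $\HH$-negligible. For $\theta\le\theta_0$, the set $Z$ is the increasing union of the sets
\[
Z_j:=\{x\in Z:\ \mu(\overline B_r(x))<\theta r^2\text{ for all }r<1/j\}\,.
\]
Theorem~\ref{thm:density}, applied with $r\to0$, gives $\HH(Z_j)\le4\pi C_F\exp(-\theta^{-\beta})$. The same bound then holds for $Z$. Letting $\theta\to0$, we obtain $\HH(Z)=0$.

In the open set $\Omega\setminus K(t)$ the function $u(t)$ has no jump. So it is a Sobolev function there, and by (E2) it solves the Euler equation.

Now assume \eqref{eq:H}. The absence of jumps on $\partial_D\Omega\setminus K(t)$ gives the boundary condition, and the energy balance follows from (E3) and \eqref{eq:closed}. To prove \eqref{eq:strongmin} we may suppose $\HH(K)<\infty$. By \cite[Proposition~4.4]{AFP}, the truncations of $v-g(t)$, extended by zero outside $\Omega$, belong to $SBV(\R^3)$, and their jumps in $\Omega_D$ lie in $K$. Hence (E2) and \eqref{eq:closed} give
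\[
\|\nabla u(t)\|_\A^2\le\|\nabla v\|_\A^2+\HH(K\setminus K(t))\,,
\]
which is \eqref{eq:strongmin}. The last assertion follows by applying the result to the weak evolution of \cite{FL}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{BG} J.-F.~Babadjian and A.~Giacomini, \emph{Existence of strong solutions for quasi-static evolution in brittle fracture}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 925--974.

\bibitem{BL} I.~Babu\v{s}ka and R.~Lipton, \emph{Optimal local approximation spaces for generalized finite element methods with application to multiscale problems}, Multiscale Model. Simul. 9 (2011), 373--406.

\bibitem{CL} M.~Carriero and A.~Leaci, \emph{Existence theorem for a Dirichlet problem with free discontinuity set}, Nonlinear Anal. 15 (1990), 661--677.

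\bibitem{Ch} A.~Chambolle, \emph{A density result in two-dimensional linearized elasticity, and applications}, Arch. Ration. Mech. Anal. 167 (2003), 211--233.

\bibitem{CCI} A.~Chambolle, S.~Conti and F.~Iurlano, \emph{Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy}, J. Math. Pures Appl. 128 (2019), 119--139.

\bibitem{CF} V.~Crismale and M.~Friedrich, \emph{Quasistatic evolution of cohesive-type fracture}, arXiv:2607.02261.

\bibitem{DFT} G.~Dal Maso, G.~A.~Francfort and R.~Toader, \emph{Quasistatic crack growth in nonlinear elasticity}, Arch. Ration. Mech. Anal. 176 (2005), 165--225.

\bibitem{DT} G.~Dal Maso and R.~Toader, \emph{A model for the quasi-static growth of brittle fractures: existence and approximation results}, Arch. Ration. Mech. Anal. 162 (2002), 101--135.

\bibitem{DCL} E.~De Giorgi, M.~Carriero and A.~Leaci, \emph{Existence theorem for a minimum problem with free discontinuity set}, Arch. Ration. Mech. Anal. 108 (1989), 195--218.

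\bibitem{FL} G.~A.~Francfort and C.~J.~Larsen, \emph{Existence and convergence for quasi-static evolution in brittle fracture}, Comm. Pure Appl. Math. 56 (2003), 1465--1500.

\bibitem{FM} G.~A.~Francfort and J.-J.~Marigo, \emph{Revisiting brittle fracture as an energy minimization problem}, J. Mech. Phys. Solids 46 (1998), 1319--1342.

\bibitem{Fr2} M.~Friedrich, \emph{On a decomposition of regular domains into John domains with uniform constants}, ESAIM Control Optim. Calc. Var. 24 (2018), 1541--1583.

\bibitem{Fr} M.~Friedrich, \emph{A compactness result in $GSBV^p$ and applications to $\Gamma$-convergence for free discontinuity problems}, Calc. Var. Partial Differential Equations 58 (2019), Paper No.~86.

\bibitem{FS} M.~Friedrich and F.~Solombrino, \emph{Quasistatic crack growth in 2d-linearized elasticity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 27--64.

\bibitem{FMT} N.~Fusco, G.~Mingione and C.~Trombetti, \emph{Regularity of minimizers for a class of anisotropic free discontinuity problems}, J. Convex Anal. 8 (2001), 349--367.

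\bibitem{KVV} R.~Kannan, S.~Vempala and A.~Vetta, \emph{On clusterings: good, bad and spectral}, J. ACM 51 (2004), 497--515.

\bibitem{LW} T.~L.~Lai and C.~Z.~Wei, \emph{Least squares estimates in stochastic regression models with applications to identification and control of dynamic systems}, Ann. Statist. 10 (1982), 154--166.

\bibitem{LSSV} C.~Leone, G.~Scilla, F.~Solombrino and A.~Verde, \emph{Regularity of minimizers for free-discontinuity problems with $p(\cdot)$-growth}, arXiv:2303.01951.

\bibitem{LSSV2} C.~Leone, G.~Scilla, F.~Solombrino and A.~Verde, \emph{Strong existence for free-discontinuity problems with non-standard growth}, arXiv:2405.06625.

\bibitem{MP} A.~M{\aa}lqvist and D.~Peterseim, \emph{Localization of elliptic multiscale problems}, Math. Comp. 83 (2014), 2583--2603.

\end{thebibliography}

\end{document}
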